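\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\M}{M}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\title{Every four-point set is 2-Ramsey in dimension 40}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We prove that every 2-coloring of 40-dimensional Euclidean space contains a monochromatic congruent copy of every set of four points. In 1973, Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus~\cite{erdos73} proved such a statement for three points, and showed that it fails in every dimension for six. For four points, the published results cover special shapes only, and most of them need a dimension that depends on the shape.
\end{abstract}

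\maketitle

\section{Introduction}

Let $X$ be a finite subset of a Euclidean space. A \emph{copy} of $X$ is a set congruent to it. We say that $X$ is \emph{$r$-Ramsey in dimension $n$} if every $r$-coloring of the Euclidean space $\E^n$ contains a monochromatic copy of $X$, and that $X$ is \emph{$r$-Ramsey} if this holds for some $n$. The colorings are arbitrary; in particular, they need not be measurable. For example, a pair of points is $r$-Ramsey in dimension $r$, since two of the $r+1$ vertices of a regular simplex must share a color.

Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer, and Straus~\cite[Theorem~8]{erdos73} proved that every three-point set, collinear or not, is 2-Ramsey in dimension 3. They also showed that this phenomenon is limited to small sets. Write $\ell_m$ for $m$ collinear points with unit gaps. By~\cite[Theorem~12]{erdos73}, $\ell_6$ is not 2-Ramsey, and $\ell_4$ is not 3-Ramsey. This leaves two questions about four points: is every four-point set 2-Ramsey, and if so, does one dimension serve for all of them?

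The known positive results mainly concern sets that lie on a sphere. Squares are 2-Ramsey in dimension 4, by a theorem of Cantwell~\cite{cantwell96}, and rectangles in dimension 5, by a theorem of T\'oth~\cite{toth96}. Nondegenerate tetrahedra~\cite{frankl90}, isosceles trapezoids~\cite{kriz92} and, by a recent classification~\cite{openai26}, all cyclic quadrilaterals are $r$-Ramsey for every $r$, in a dimension that is allowed to depend on the set. No theorem of the latter kind can apply to a non-cyclic planar quadrilateral or to four collinear points, because a set that lies on no sphere fails to be $r$-Ramsey for some $r$~\cite{erdos73}.

For such sets, attention has gone to variants of the problem. Juh\'asz~\cite{juhasz79} showed that a red-blue coloring of the plane with no red $\ell_2$ has a blue copy of every planar four-point set. Moore and Sagdeev~\cite{moore26} found a monochromatic unit rhombus in every 2-coloring of the plane, with angles that depend on the coloring. In the negative direction, Currier, Moore, and Yip~\cite{currier24} colored every $\E^n$ with no red $\ell_4$ and no blue $\ell_{14}$.

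We answer both questions affirmatively:

\begin{theorem}
	\label{main}
	Every 2-coloring of $\E^{40}$ contains a monochromatic copy of every four-point set.
\end{theorem}

The examples $\ell_4$ and $\ell_6$ show that no increase in the dimension would allow three colors, or six points. We do not decide the case of five points, and we do not claim that 40 is the least possible dimension.

\section{Setup}

Fix a coloring $c : \E^{40} \to \{-1,1\}$ and a four-point set $X$. We may assume that $X \subset \E^4$. We will work with copies of $X$ in $\E^4$, and average over a family of isometric embeddings of $\E^4$ into $\E^{40}$.

Identify $\E^4$ with the quaternions $\HH$, and $\E^{40}$ with $\HH^{10}$. For $w = (w_1, \dots, w_{10}) \in \HH^{10}$ and $x \in \HH$, put $wx = (w_1x, \dots, w_{10}x)$. This product is bilinear over the reals, and $|wx| = |w|\,|x|$. Let $W \subset \E^{40}$ be the set of vectors that have six of their forty real coordinates equal to $\pm 1/\sqrt6$, and the rest equal to $0$. These are unit vectors, so the map
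\[
	x \mapsto a + wx
\]
is an isometric embedding of $\E^4$ for every $a \in \E^{40}$ and every $w \in W$.

To average over $a$, we use the fact that every abelian group has an invariant mean (see, e.g.,~\cite{greenleaf69}). That is, there is a linear functional $f \mapsto \M_a f(a)$, defined on all bounded functions on $\E^{40}$, which is nonnegative on nonnegative functions, sends the constant function $1$ to $1$, and satisfies $\M_a f(a+z) = \M_a f(a)$ for every $z$. The \emph{density} of a set $S \subseteq \E^{40} \times W$ is
\[
	\frac{1}{|W|} \sum_{w \in W} \M_a \mathbf{1}_S(a,w).
\]
Density is finitely additive, and a set of positive density is nonempty.

Call a four-point subset of $\E^{40}$ \emph{even} if it has an even number of points of each color. For a four-point set $Y \subset \E^4$ and a vector $v \in \E^4$, we keep track of three quantities:
\begin{itemize}
\item $m(Y)$, the density of the pairs $(a,w)$ for which $a + wY$ is monochromatic;
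\item $p(Y)$, the density of the pairs $(a,w)$ for which $a+wY$ is even;
\item $\gamma(v) = \frac{1}{|W|} \sum_{w \in W} \M_a\, c(a)c(a+wv)$, the correlation of the coloring along $v$.
\end{itemize}
Consider the sum of $c(z)c(z')$ over the six pairs $\{z,z'\}$ in a four-point set. It equals $6$ if the set is monochromatic, $-2$ if the set is even but not monochromatic, and $0$ otherwise. Averaging this over the sets $a + wY$, and using the invariance of $\M$, gives
\[
	\sum_{\{y,y'\} \subset Y} \gamma(y'-y) = 6m(Y) - 2\bigl(p(Y) - m(Y)\bigr).
\]
(The order within a pair is irrelevant, since $\gamma(-v) = \gamma(v)$.) Equivalently,
\begin{equation}
	\label{eq:identity}
	m(Y) = \frac14\, p(Y) + \frac18 \sum_{\{y,y'\} \subset Y} \gamma(y'-y).
\end{equation}

We will bound each $\gamma(v)$ below by a small negative constant. We will then bound $p(Y)$ below on average, by finding an odd number of copies of $X$ that cover every point an even number of times. Lavrov~\cite{lavrov16} combined a count of pairs with such an even cover to bound the Hales--Jewett number $\mathrm{HJ}(4,2)$, and a related count of evenly colored four-term progressions appears in the work of Cameron, Cilleruelo, and Serra~\cite{cameron07}. In our setting the copies cannot be rescaled, and the size of the cover has to stay bounded however flat or lopsided $X$ may be.

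\section{Showing that $\gamma(v)$ is almost nonnegative}

For a measurable coloring, the correlation at a given distance can be bounded below by the minimum of a Bessel function, as in the work of de Oliveira Filho and Vallentin~\cite{oliveira10}. Averaging over the finite set $W$ instead of the unit sphere lets us handle arbitrary colorings. The Bessel function is then replaced by a Krawtchouk polynomial, familiar from Delsarte's bounds for codes~\cite{delsarte73}.

\subsection{A bound for a symmetric polynomial}

Let $e_k$ denote the $k$-th elementary symmetric polynomial in 40 variables.

\begin{lemma}
\label{lemma:polynomial}
For every $z \in [-1,1]^{40}$,
\[
	e_6(z) \ge -\frac{1}{525} \binom{40}{6}.
\]
\end{lemma}
\begin{proof}
The polynomial $e_6$ is affine in each variable, so it attains its minimum at a vertex of the cube. Assume therefore that $z \in \{-1,1\}^{40}$, and let $s = z_1 + \dots + z_{40}$.

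Multiplying a monomial of $e_k$ by $z_i$ either adds the variable $z_i$ to it or, since $z_i^2=1$, removes that variable. In the product $s\,e_k$, each monomial of degree $k+1$ arises in $k+1$ ways, and each monomial of degree $k-1$ arises in $41-k$ ways. Hence $s\,e_k = (k+1)e_{k+1} + (41-k)e_{k-1}$. In terms of $P_k = k!\,e_k(z)$, this says that
\[
	P_{k+1} = sP_k - k(41-k)P_{k-1}.
\]
Starting from $P_0 = 1$ and $P_1 = s$, we find
\begin{align*}
	P_2 &= s^2 - 40, \\
	P_3 &= s^3 - 118s, \\
	P_4 &= s^4 - 232s^2 + 4560, \\
	P_5 &= s^5 - 380s^3 + 22\,024s, \\
	P_6 &= s^6 - 560s^4 + 63\,784s^2 - 820\,800.
\end{align*}
The last polynomial can be rewritten as
\[
	P_6 = (s^2-304)^2(s^2+48) + 552s^2 - 5\,256\,768,
\]
so $P_6 \ge -5\,256\,768$. Since $6!\binom{40}{6} = 2\,763\,633\,600 > 525 \cdot 5\,256\,768$, the lemma follows.
\end{proof}

\subsection{Transferring the bound to the coloring}

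We use the Herglotz--Bochner theorem (see, e.g.,~\cite{rudin62}): if $\psi$ is a positive definite function on $\Z^n$ with $\psi(0)=1$, then $\psi(k) = \int e^{i k \cdot \theta}\, d\mu(\theta)$ for some probability measure $\mu$ on $[0,2\pi)^n$.

\begin{lemma}
\label{lemma:correlation}
For every $v \in \E^4$, we have $\gamma(v) \ge -\frac{1}{525}$.
\end{lemma}
\begin{proof}
For $k \in \Z^{40} \subset \HH^{10}$, let $T(k) = kv/\sqrt6$ and
\[
	\psi(k) = \M_a\, c(a)\,c(a + T(k)).
\]
Then $\psi(0)=1$. The map $T$ is additive and $\M$ is invariant, so for any $k_1, \dots, k_r \in \Z^{40}$ and any complex numbers $\lambda_1, \dots, \lambda_r$,
\[
	\sum_{j,l} \lambda_j \overline{\lambda_l}\, \psi(k_j - k_l) = \M_a \Bigl| \sum_j \lambda_j\, c(a + T(k_j)) \Bigr|^2 \ge 0.
\]
Thus $\psi$ is positive definite. Let $\mu$ be the corresponding probability measure.

By definition, $\gamma(v)$ is the average of $\psi(k)$ over the vectors $k$ with six entries $\pm1$ and all other entries $0$. If we fix the support $I$ of $k$ and average over the signs, $e^{ik\cdot\theta}$ becomes $\prod_{j \in I} \cos\theta_j$. Averaging over $I$ as well, we get
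\[
	\gamma(v) = \binom{40}{6}^{-1} \int e_6(\cos\theta_1, \dots, \cos\theta_{40})\, d\mu(\theta).
\]
By Lemma~\ref{lemma:polynomial}, this is at least $-\frac1{525}$.
\end{proof}

\section{Showing that $p(Y)$ cannot always be small}

In this section, the \emph{sum} of a list of finite subsets of $\E^4$ is their symmetric difference: the set of points that belong to an odd number of sets on the list. A list may contain repetitions. A \emph{square} is the set of four vertices of a square. A \emph{box} is the set of eight vertices of a three-dimensional rectangular parallelepiped, and its \emph{diagonal} is the largest distance between two of them.

We first label the points of $X$. Let $x_4$ be a point whose distance to its nearest neighbor in $X$ is as large as possible. Call this distance $\rho$, let $x_3$ be a nearest neighbor of $x_4$, and let $x_1, x_2$ be the other two points. Then
\begin{equation}
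	\label{eq:labels}
	|x_4 - x_j| \ge \rho \quad (j=1,2,3), \qquad |x_3 - x_4| = \rho, \qquad |x_1 - x_2| \le 3\rho.
\end{equation}
To see the last inequality, note that every point of $X$ is within $\rho$ of another one. So either $|x_1 - x_2| \le \rho$, or each of $x_1$ and $x_2$ is within $\rho$ of $x_3$ or $x_4$.

\subsection{Building boxes from copies of $X$}

We will cancel the points $x_1$, $x_2$, and $x_3$ with three commuting reflections. The following lemma provides the mirrors.

\begin{lemma}
\label{lemma:frame}
Let $r>0$, and let $y_1, \dots, y_k$ be vectors of length at least $r$ in a Euclidean vector space $V$ of dimension $k+1$. If $b_1, \dots, b_k$ are positive and $b_1^2 + \dots + b_k^2 < r^2$, then there are orthonormal vectors $u_1, \dots, u_k \in V$ with $u_j \cdot y_j = b_j$ for every $j$.
\end{lemma}
\begin{proof}
We induct on $k$, the case $k=0$ being vacuous. Choose a unit vector $n \in V$ orthogonal to all of $y_1, \dots, y_k$. Let $t = b_k/|y_k|$, so that $0 < t \le b_k/r < 1$, and put
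\[
	u_k = t\,\frac{y_k}{|y_k|} + \sqrt{1-t^2}\; n.
\]
This is a unit vector with $u_k \cdot y_k = b_k$.

For $j<k$, let $y_j'$ be the projection of $y_j$ onto the $k$-dimensional space $u_k^\perp$. Since $|u_k \cdot y_j| \le t|y_j|$, we have
\[
	|y_j'|^2 \ge (1-t^2)|y_j|^2 \ge r^2 - b_k^2 > b_1^2 + \dots + b_{k-1}^2.
\]
The induction hypothesis, with $\sqrt{r^2 - b_k^2}$ in place of $r$, gives orthonormal vectors $u_1, \dots, u_{k-1} \in u_k^\perp$ such that $u_j \cdot y_j = u_j \cdot y_j' = b_j$.
\end{proof}

\begin{lemma}
\label{lemma:box}
Every box in $\E^4$ with diagonal less than $2\rho$ is a sum of $8$ copies of $X$.
\end{lemma}
\begin{proof}
Let the edge lengths of the box be $2b_1$, $2b_2$, and $2b_3$, so that $b_1^2+b_2^2+b_3^2 < \rho^2$. By~\eqref{eq:labels} and Lemma~\ref{lemma:frame}, there are orthonormal vectors $u_1,u_2,u_3 \in \E^4$ with $u_j \cdot (x_4 - x_j) = b_j$.

Let $\sigma_j$ be the reflection in the hyperplane through $x_j$ with normal $u_j$. The normals are orthogonal, so $\sigma_1,\sigma_2,\sigma_3$ commute and generate a group $G$ of order 8. Consider the sum of the copies $gX$ for $g \in G$.

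For $j \le 3$, the elements $g$ and $g\sigma_j$ send $x_j$ to the same point, so the images of $x_j$ cancel in pairs. What remains is the set of images of $x_4$, which are the eight points
\[
	x_4 - \sum_{j \in I} 2b_ju_j, \qquad I \subseteq \{1,2,3\}.
\]
They form a box congruent to the given one. An isometry of $\E^4$, applied to all eight copies, moves it into the required position.
\end{proof}

\subsection{Building pairs from boxes}

\begin{lemma}
\label{lemma:pair}
Every pair of distinct points in $\E^4$ at distance at most $3\rho$ is a sum of $72$ copies of~$X$.
\end{lemma}
\begin{proof}
For $t>0$, consider the following three squares in the plane:
\begin{align*}
	A &= \{(-2t,0),\ (-t,t),\ (0,0),\ (-t,-t)\}, \\
	B &= \{(2t,0),\ (t,t),\ (0,0),\ (t,-t)\}, \\
	C &= \{(-t,t),\ (t,t),\ (t,-t),\ (-t,-t)\}.
\end{align*}
Their sum is $\{(-2t,0), (2t,0)\}$, and their sides have lengths $\sqrt2\,t$, $\sqrt2\,t$, and $2t$. Thus, in any plane containing it, a pair at distance $h$ is a sum of three squares of side at most $h/2$.

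The same identity expresses a square in terms of boxes. A square of side $s$ consists of a pair $P$ at distance $s$ and the translate of $P$ by a vector $u$ of length $s$ orthogonal to the line through $P$. Choose a plane that contains $P$ and is orthogonal to $u$. In this plane, write $P$ as a sum of three squares of side at most $s/2$. Each of these, together with its translate by $u$, is a box, and the three boxes sum to the original square. Their squared diagonals are at most
\[
	\frac{s^2}{4} + \frac{s^2}{4} + s^2 = \frac{3s^2}{2}.
\]

Combining the two steps, a pair at distance $h$ is a sum of nine boxes with squared diagonals at most $\frac32 (h/2)^2 = \frac38 h^2$. When $h \le 3\rho$, this is at most $\frac{27}{8}\rho^2 < 4\rho^2$. So Lemma~\ref{lemma:box} applies to each of the nine boxes.
\end{proof}

\begin{lemma}
\label{lemma:even}
There are copies $Y_1, \dots, Y_{145}$ of $X$ in $\E^4$, not necessarily distinct, such that
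\[
	\sum_{k=1}^{145} p(Y_k) \ge 1.
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:labels} and Lemma~\ref{lemma:pair}, each of the pairs $\{x_1,x_2\}$ and $\{x_3,x_4\}$ is a sum of 72 copies of $X$. Let $Y_1, \dots, Y_{144}$ be these copies, whose sum is $X$, and let $Y_{145} = X$. Then every point of $\E^4$ belongs to $Y_k$ for an even number of indices $k$. For every $a \in \E^{40}$ and $w \in W$, it follows that
\[
	\prod_{k=1}^{145}\ \prod_{y \in Y_k} c(a+wy) = 1.
\]
The product over $y \in Y_k$ equals $1$ if $a + wY_k$ is even, and $-1$ otherwise. As $(-1)^{145} = -1$, at least one of the sets $a+wY_k$ is even. Hence the 145 sets whose densities are $p(Y_1), \dots, p(Y_{145})$ cover $\E^{40} \times W$, and the inequality follows.
\end{proof}

\section{Finishing the proof of Theorem~\ref{main}}

Apply Lemma~\ref{lemma:correlation} to each of the six correlations in~\eqref{eq:identity}. For every four-point set $Y \subset \E^4$, this gives
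\[
	m(Y) \ge \frac14\, p(Y) - \frac{6}{8 \cdot 525} = \frac14\, p(Y) - \frac{1}{700}.
\]
Averaging over the copies of $X$ provided by Lemma~\ref{lemma:even}, we obtain
\[
	\frac{1}{145} \sum_{k=1}^{145} m(Y_k) \ge \frac{1}{580} - \frac{1}{700} = \frac{3}{10\,150} > 0.
\]
So $m(Y_k)>0$ for some $k$, and there are $a \in \E^{40}$ and $w \in W$ for which $a + wY_k$ is monochromatic. This set is a copy of $X$, which proves the theorem. (In the sense of the average above, more than one in every $3400$ of the copies $a+wY_k$ is monochromatic, whatever the coloring and whatever the shape of $X$.)

\end{document}
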